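\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{satz}{Theorem}[section]
\newtheorem{kor}[satz]{Corollary}
\newtheorem{lem}[satz]{Lemma}
\newtheorem{pro}[satz]{Proposition}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\WD}{{\rm WD}}
\newcommand{\Spec}{{\rm Spec}\,}
\newcommand{\gr}{{\rm gr}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\ur}{{\rm ur}}
\newcommand{\Qp}{{\mathbb Q}_p}
\newcommand{\oo}{{\mathfrak o}}
\newcommand{\pp}{{\mathfrak p}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\br}{{\mathbf r}}
\newcommand{\mon}{{\mathsf N}}
\newcommand{\pf}{{\sc Proof:} }
\newcommand{\eb}{\hfill$\Box$\medskip}

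\begin{document}

\begin{center}{\bf Invariant norms on locally algebraic representations of $\GL_n(F)$:\\ the Breuil--Schneider conjecture}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract} For a finite extension $F$ of $\Qp$ we prove the Breuil--Schneider conjecture for $\GL_n(F)$. There is no condition on $p$, on $n$, on the weights or on the Weil--Deligne representation, and the locally algebraic representation may be reducible. In particular, a locally unitary irreducible principal series representation admits an invariant norm. The reducible case rests on an Ihara lemma at $p$, which we deduce from a Greenberg--Stevens relation on a patched eigenvariety.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $p$ be any prime and $F$ a finite extension of $\Qp$. Our coefficient field $E$ is a finite extension of $\Qp$, with ring of integers $\oo$ and residue field $k$. We enlarge it whenever convenient.

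Grosse-Kl\"onne \cite{GK} constructs explicit Hecke lattices in the pro-$p$-Iwahori invariants of locally unitary, tamely ramified principal series representations of $\GL_n(F)$. The question behind his construction is whether the representation itself has an invariant norm. For irreducible principal series this is a special case of a conjecture of Breuil and Schneider \cite{BS}, which we now recall.

A {\it weight} is a family of integers $h=(h_{\tau,1}<\dots<h_{\tau,n})_{\tau:F\to E}$. Let $W(h)$ be the irreducible algebraic representation of $\GL_n(F)$ with highest weight $(-h_{\tau,i}+i-1)_{\tau,i}$. Put $\nu=|.|_F$. Let $(r,\mon)$ be an $n$-dimensional Frobenius semisimple Weil--Deligne representation. Let $\pi(r,\mon)$ be the standard module whose Langlands quotient corresponds to $(r,\mon)$, twisted by $\nu^{(n-1)/2}\circ\det$. It is parabolically induced from an essentially square integrable representation, and it may be reducible. Put $\pi(r)=\pi(r,0)$. For a uniformizer $\varpi$ put $t_N(r)=v_F(\det r(\varpi))$, and call $t_N(r)/\dim r$ the {\it slope} of $r$.

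\begin{satz}\label{main} The following conditions are equivalent:

(i) $\pi(r,\mon)\otimes W(h)$ admits a $\GL_n(F)$-invariant norm.

(ii) There is a de Rham representation $\rho$ of $G_F$ with Hodge--Tate weights $h$ whose Weil--Deligne representation has Frobenius semisimplification $(r,\mon)$.

(iii) For every subrepresentation $r'$ of the Weil group representation $r$ we have
\begin{equation}\label{NH} t_N(r')\ \ge\ \sum_\tau\sum_{i\le\dim r'}h_{\tau,i},\qquad\mbox{with equality for }r'=r.\end{equation}

(iv) $\pi(r,\mon)\otimes W(h)$ embeds into an admissible unitary Banach space representation of $\GL_n(F)$.
\end{satz}

The equivalence of (i) and (ii) is \cite[Conjecture 4.3]{BS}. We use the normalization of \cite{CEG}, which differs from that of \cite{BS} by a unitary twist. Hu \cite{Hu} proved (i)$\Rightarrow$(ii). The implication (ii)$\Rightarrow$(iii) says that the Newton polygon lies above the Hodge polygon, and (iv)$\Rightarrow$(i) is trivial. Our task is (iii)$\Rightarrow$(iv).

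If $r$ is a sum of characters and $W(h)$ is trivial, then (\ref{NH}) is the balancedness condition of \cite{GK}. We obtain the following.

\begin{kor}\label{ps} Let $V$ be a smooth principal series representation of $\GL_n(F)$ satisfying this condition. If $V$ is irreducible, or more generally if its socle is generic, then $V$ admits an invariant norm. In all cases $V$ admits an invariant seminorm whose kernel has no generic constituent.
\end{kor}

For $\GL_2(\Qp)$ the conjecture follows from the $p$-adic local Langlands correspondence. For smooth tamely ramified principal series of $\GL_2(F)$ it is due to Vign\'eras \cite{Vi}, and for indecomposable $(r,\mon)$ to Sorensen \cite{So}. For $p\nmid 2n$, Caraiani, Emerton, Gee, Geraghty, Pa\v sk\=unas and Shin \cite{CEG} treat potentially crystalline $\rho$ which lie on an automorphic component and for which $\pi(r)$ is irreducible. Pyvovarov allows monodromy \cite{Py1}, and obtains reducible cases under a generic Fontaine--Laffaille hypothesis on $\overline\rho$ \cite{Py2}. For recent progress on automorphy of components see \cite{BLL}.

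We follow the strategy of \cite{CEG} and look for $\pi(r,\mon)\otimes W(h)$ inside a patched representation $\Pi$. Three difficulties have to be overcome.

First, $\rho$ has to lie on an automorphic component. We may choose $\rho$, and we show that a general Hodge filtration makes it potentially diagonalizable. The argument joins two modifications on the Fargues--Fontaine curve by means of the coordinates of \cite{FKMM} on spaces of maps to a flag variety.

Secondly, the primes dividing $2n$ have to be allowed. We realize $\GL_n$ as a Levi factor of $\GL_N$ for a suitable $N$ prime to $2p$, and use a residual representation with solvable image.

Thirdly, if $\pi(r)$ is reducible then patching only gives a non-zero map from $\pi(r)\otimes W(h)$ to $\Pi$. This map could factor through a non-generic quotient. Excluding this is the main point of the paper. Reducibility is caused by pairs of constituents $r_{i+1}\cong r_i\nu^{-1}$ of $r$. On the eigenvariety, let $f$ be the function whose vanishing expresses this relation, and let $w$ be the difference of the two corresponding weights. A cup product computation in the manner of Greenberg and Stevens \cite{GS} shows that $f$ divides $w$. As the eigenvariety sheaf is flat over weight space, $f$ then acts with constant rank on the Jacquet module of the patched family. This allows us to transport the absence of non-generic subrepresentations from the generic fibre to the special fibre.

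Section \ref{flags} is purely local and treats the first difficulty. Section \ref{patch} constructs $\Pi$. In section \ref{lav1} we prove that $f$ divides $w$, and in section \ref{lav2} we deduce the Ihara lemma. Section \ref{norms} concludes.

Uniformizers correspond to geometric Frobenius elements, and $\WD$ is covariant. The cyclotomic character $\epsilon$ has Hodge--Tate weight $-1$, so that $\WD(\epsilon)=\nu$. We write $\ur(\alpha)$ for the unramified character with $\varpi\mapsto\alpha$.

\section{Flags on the Fargues--Fontaine curve}\label{flags}

Let $X$ be the Fargues--Fontaine curve for $E$ and ${\mathbb C}_p^\flat$. We use the following facts from \cite{FF}. The scheme $X$ is Dedekind, $H^0(X,\cO)=E$, and $H^1(X,\cL)=0$ for line bundles $\cL$ of degree $\ge0$. Spaces of global sections are $E$-Banach spaces. The residue field $C_P$ at a closed point $P$ is an untilt of ${\mathbb C}_p^\flat$. Hence it is algebraically closed and has the same value group and residue field as $\overline E$. We write $\infty$ for the divisor of the period $t$, and $z$ for the coordinate of ${\mathbb A}^1={\mathbb A}^1_E$.

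\begin{lem}\label{zast} Let $\cV^0$ and $\cV^1$ be trivial bundles of rank $n$ on $X$, equipped with full flags of subbundles whose graded pieces are identified with the same line bundles $\cL_1,\dots,\cL_n$. There is an open subset $U\subset X\times{\mathbb A}^1$ containing the fibres $z=0$ and $z=1$, and a bundle $\cV$ on $U$ with the following properties. It has a flag whose graded pieces are identified with the $\cL_i$. It specializes to the given data at $z=0,1$. It is a successive extension of trivial line bundles.
\end{lem}

\pf Put $\cN_i=(\cL_1\otimes\dots\otimes\cL_i)^{-1}$. In steps 1 and 2 let $\cV$ be one of the two given bundles, with flag $\cF_\bullet$. A basis $g=(g_1,\dots,g_n)$ of $H^0(\cV)$ gives a second flag ${\mathcal G}^i=\langle g_i,\dots,g_n\rangle$. It also gives sections $\Delta_i:\det\cF_i\to\det(\cV/{\mathcal G}^{i+1})=\cO$ of $\cN_i$.

Step 1: {\it We can choose $g$ such that all $\Delta_i$ are non-zero and their divisors satisfy $D_i\cap D_{i+1}=\emptyset$.}

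For $0<i<n$, the section $\Delta_i$ is, up to a constant, the determinant of $g_{i+1},\dots,g_n$ in $\cV/\cF_i$. Let $Z\subset X\times H^0(\cV)^n$ be the locus where two consecutive such determinants vanish. Over each point of $X$ they are distinct irreducible polynomials in $g$. So all fibres of $Z\to X$ have codimension at least two.

Choose a basis $g$ with all $\Delta_i\ne0$. Then $Z$ meets $X\times\{g\}$ over finitely many points $P_j$. A general line through $g$ defined over $E$ misses the generic fibre of $Z$ and is not contained in any $Z_{P_j}$. The product of $X$ with this line meets $Z$ over finitely many points of $X$, and no such fibre is the whole line. So the intersection is finite, and almost all $E$-points of the line have the required property.

Step 2: {\it There are isomorphisms $\beta_i:\cN_{i-1}|_{D_i}\to\cN_i|_{D_i}$ such that}
\begin{equation}\label{normal}\cV=\{(v_i)\in\textstyle\bigoplus_{i=1}^n\cN_{i-1}\ ;\ v_{i+1}|_{D_i}=\beta_i(v_i|_{D_i})\mbox{ for }0<i<n\}.\end{equation}

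Generically $\cV$ is the sum of the lines $\cF_i\cap{\mathcal G}^i$, which are trivialized by $g_i$ modulo ${\mathcal G}^{i+1}$. Let $v_i$ be $\Delta_{i-1}$ times the $i$-th coordinate. Where $\Delta_j$ is a unit we have $\cV=\cF_j\oplus{\mathcal G}^{j+1}$, compatibly with both flags. By step 1, $\cV$ therefore decomposes at each point into blocks of rank at most two. A block of rank two occurs at a point of some $D_i$. There it projects onto both $\cN_{i-1}$ and $\cN_i$, and it meets them in $\cN_{i-1}(-D_i)$ and $\cN_i(-D_i)$. Goursat's lemma gives (\ref{normal}).

In this description $\cF_i$ is given by $v_j=0$ for $j>i$. The identification of $\gr_i\cF$ with $\cL_i$ is the embedding $\Delta_i:\cL_i\to\cN_{i-1}$.

Step 3: Let $\Delta_i^e,\beta_i^e$ be the data attached to $\cV^e$, for $e=0,1$. Lift $\beta_i^e$ to a rational section of $\cN_i\otimes\cN_{i-1}^{-1}$ which is regular along $D_i^0\cup D_i^1$. Put
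$$\Delta_i=(1-z)\Delta_i^0+z\Delta_i^1,\qquad\beta_i=(1-z)\beta_i^0+z\beta_i^1,$$
and let $D_i$ now be the divisor of $\Delta_i$ in $X\times{\mathbb A}^1$. Remove $D_n$. For each $i$ remove the points of $D_i$ at which $\beta_i$ is not a regular unit. What remains is an open set $U$ containing both fibres. Define $\cV$ on $U$ by (\ref{normal}).

The congruences in (\ref{normal}) can be solved locally, both upwards and downwards. Hence the flag $\{v_j=0\mbox{ for }j>i\}$ has graded pieces $\cN_{i-1}(-D_i)\cong\cL_i$. The flag $\{v_j=0\mbox{ for }j<i\}$ has graded pieces $\cN_{i-1}(-D_{i-1})\cong\cO$. The construction commutes with restriction to $z=0,1$, since $D_i$ contains neither fibre.\eb

For an affinoid $E$-algebra $A$ put
$$B_{e,A}=\varinjlim_m H^0(X,\cO(m\infty))\,\widehat\otimes_E A,\qquad B_A^+=\varprojlim_m(B^+_{\rm dR}/t^m)\,\widehat\otimes_{\Qp}A.$$
An {\it $A$-bundle} is a pair of finite projective modules over $B_{e,A}$ and $B_A^+$, together with an identification of their extensions to $B_A^+[1/t]$. We define $H^0$ and $H^1$ by the resulting two term complex. A bundle $\cL$ on $X$ gives an $A$-bundle $\cL_A$. Short exact sequences of $E$-Banach spaces split, so $H^0(\cL_A)=H^0(\cL)\widehat\otimes A$, and $H^1(\cL_A)=0$ for a line bundle of degree $\ge0$. Consequently:
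\begin{equation}\label{split}\begin{array}{l}\mbox{an $A$-bundle with a flag whose graded pieces come from line}\\ \mbox{bundles on $X$ of non-increasing degrees is split.}\end{array}\end{equation}

\begin{lem}\label{aff} Let $U\subset X\times{\mathbb A}^1$ be open and contain the fibres $z=0,1$. There is a connected affinoid subdomain ${\rm Sp}\,A$ of the unit disc, containing $0$ and $1$, such that $\Spec B_{e,A}$ and $\Spec B_A^+$ map into $U$.
\end{lem}

\pf A curve in the complement of $U$ is defined by an element of $H^0(\cL)[z]$ whose value at $z=0$ vanishes nowhere. So $\cL$ is trivial, and the curve is defined by some $f\in E[z]$ with $f(0)f(1)\ne0$.

The other components of the complement are closed points $(P,z_P)$ with $z_P\in C_P-\{0,1\}$. As $C_P$ has the same value group and residue field as $\overline E$, there is an $a\in\overline E$ with $|z_P-a|<\min(|z_P|,|z_P-1|)$. The minimal polynomial $f$ of $a$ then satisfies $|f(z_P)|<\min(|f(0)|,|f(1)|)$.

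Define ${\rm Sp}\,A$ by the inequalities $|f(z)|\ge\min(|f(0)|,|f(1)|)$ for these finitely many polynomials $f$. It is the complement of finitely many open discs, hence connected. In the first case $f$ is a unit in $A$. In the second case the fibre over $P$ is the spectrum of $C_P\widehat\otimes_E A$. In this ring $f(z)-f(z_P)$ is a unit, and hence so is $z-z_P$.\eb

Let $K/F$ be finite Galois and let $D$ be a $(\varphi,{\rm Gal}(K/F))$-module of rank $n$ with coefficients in $E$. Let $e_1,\dots,e_n$ be a basis of the associated $F\otimes E$-module $D_{\rm dR}$. The bundle $\cE(D)$ on $X$ has completion $\Lambda=D_{\rm dR}\otimes_FB^+_{\rm dR}$ at $\infty$.

Fix a weight $h$, and write $t^{h_j}$ for the element of $B_{\rm dR}\otimes E$ with components $t^{h_{\tau,j}}$. For $u\in\GL_n(B_A^+)$ let $\cE(u)$ be the modification of $\cE(D)_A$ whose lattice is spanned by the $t^{-h_j}ue_j$. If $A=E$ and $u$ has entries in $F'\otimes E$, with $F'/F$ finite, then $\cE(u)$ is the bundle of the filtration whose steps are spanned by $ue_j,\dots,ue_n$. This filtration is admissible if and only if $\cE(u)$ is trivial. In that case the associated representation of $G_{F'}$ is $H^0(\cE(u))$; see \cite[Chapter 10]{FF}.

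\begin{lem}\label{pert} Suppose that $\cE(u)$ is a trivial $A$-bundle. Let $u'\in\GL_n(F'\otimes A)$ be sufficiently close to $u$ modulo a sufficiently high power of $t$. Then $H^0(\cE(u'))$ is free of rank $n$ over $A$ and carries a continuous action of $G_{F'}$. At each point $x$ of ${\rm Sp}\,A$ the filtration defined by $u'(x)$ is admissible, and $H^0(\cE(u'))$ specializes to the associated representation.
\end{lem}

\pf After a cyclotomic twist we may assume that $h\le0$ and that $H^1(\cE(D)_A)=0$. Then the cohomology of $\cE(u)$ is computed by the map
$$H^0(\cE(D))\,\widehat\otimes A\longrightarrow\big(\Lambda/\textstyle\sum_j t^{-h_j}B^+_{\rm dR}e_j\big)\,\widehat\otimes A,\qquad v\mapsto u^{-1}v.$$
By hypothesis this map is surjective with kernel $A^n$. Its target is orthonormalizable, so it has a continuous $A$-linear section. The map for $u'$ is close to it in operator norm. Hence it is also split surjective with kernel isomorphic to $A^n$, and this persists under specialization. A bundle on $X$ with $H^1=0$ and finite dimensional $H^0$ is trivial. Finally, the lattice defining $\cE(u')$ is stable under $G_{F'}$.\eb

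Recall from \cite[\S1.4]{BLGGT} that a representation is {\it potentially diagonalizable} if its restriction to some open subgroup is crystalline and lies on the same irreducible component of the crystalline lifting ring as a sum of characters. This does not depend on the lattice, and it holds for crystalline representations which are successive extensions of characters \cite[Lemmas 1.4.1 and 1.4.3]{BLGGT}.

Consider a continuous family of crystalline representations of fixed weight over a smooth connected affinoid. On an open subgroup the family is trivial modulo $p$. It then maps into one irreducible component of the crystalline lifting ring of the trivial representation. The generic fibre of that ring is regular \cite{Ki}. So if one member of the family is potentially diagonalizable, then all members are.

We say that a filtration of weight $h$ is {\it transversal} to a subspace of dimension $a$ if, for each $\tau$, it induces the jumps $h_{\tau,1},\dots,h_{\tau,a}$ on that subspace.

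\begin{pro}\label{pd} Let $D$ be a $\varphi$-module over $K$ with a full flag of $\varphi$-submodules whose graded pieces have non-decreasing slopes. An admissible filtration of weight $h$ which is transversal to this flag defines a potentially diagonalizable representation.
\end{pro}

\pf We may enlarge $K$. Choose the basis $e_j$ adapted to the flag.

Step 1: {\it There is a transversal admissible filtration of weight $h$ with potentially diagonalizable representation.}

The Newton polygon lies above the Hodge polygon. So the vector of slopes, suitably normalized, is a rational convex combination of the permutations of the average of the $h_\tau$. Choose $K'/K$ whose degree is a multiple of the denominators. Assign these permutations, with the corresponding multiplicities, to the extensions to $K'$ of each embedding of $K$. This gives a filtration over $K'$ which is split by the $e_j$ and for which each graded piece of the flag is admissible. Its representation is a successive extension of characters. Now apply Lemma \ref{pert} to a small polydisc in the flag variety. The resulting family has transversal members.

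Step 2: The given filtration and the one from step 1 are defined by upper triangular unipotent matrices $u_0$ and $u_1$ over $K\otimes E$. The trivial bundles $\cE(u_0)$ and $\cE(u_1)$ inherit flags from $D$. Their $j$-th graded piece $\cL_j$ is in both cases the modification of $\cE(\gr_jD)$ by $t^{-h_j}$. Lemmas \ref{zast} and \ref{aff} give a flagged $A$-bundle $\cV$ interpolating them. By (\ref{split}) it is trivial.

Lift the generators $t^{-h_j}e_j$ of the graded pieces to a basis $v_j$ of the $B_A^+$-lattice of $\cV$, adapted to the flag. Adding terms linear in $z$, we arrange that $v_j$ specializes to $t^{-h_j}u_ee_j$ at $z=e$, for $e=0,1$. Modify $\cV$ by taking the lattice spanned by the $t^{h_j}v_j$. The result has graded pieces $\cE(\gr_jD)_A$, whose degrees are non-increasing. By (\ref{split}) it is isomorphic to $\cE(D)_A$, by an isomorphism inducing the identity on graded pieces.

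At $z=0,1$ this isomorphism differs from the given one by unipotent automorphisms of $\cE(D)$. We correct it by their linear interpolation. Then $\cV=\cE(u)$ for a unipotent $u\in\GL_n(B_A^+)$ with $u(0)=u_0$ and $u(1)=u_1$.

Step 3: Write $u=(1-z)u_0+zu_1+z(1-z)u''$. The field $\overline K$ is dense in $B^+_{\rm dR}$ \cite{Co}. So we can approximate $u''$ by a strictly upper triangular matrix over $K'\otimes A$, for some finite extension $K'/K$. Lemma \ref{pert} now yields a crystalline family over ${\rm Sp}\,A$ which contains both representations.\eb

Call a representation $\widetilde r$ of the Weil group {\it cyclic} if $\widetilde r=\bigoplus_j r_j\otimes J_j$, where the $r_j$ are irreducible and pairwise non-isomorphic and $J_j$ is unramified and given by one unipotent Jordan block. Then $\widetilde r$ has finitely many subrepresentations, and the socle of each quotient is multiplicity free. Each ordering of the constituents comes from a unique flag. Let $D$ be the $(\varphi,{\rm Gal}(K/F))$-module attached to $\widetilde r$ by \cite[Proposition 4.1]{BS}, and fix a flag of $D$ as in Proposition \ref{pd}.\medskip

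{\bf Definition:} A filtration of weight $h$ on $D_{\rm dR}$ is {\it general} if the following conditions hold.

(G1) It is transversal to the fixed flag and to all subrepresentations of $\widetilde r$.

(G2) Consider a subquotient of $\widetilde r$ with irreducible subrepresentation $r'$ and quotient $r''\cong r'\nu^{-1}$. It splits uniquely. By (G1), one step of the induced filtration is the graph of maps $X_\tau:D_{{\rm dR},\tau}(r'')\to D_{{\rm dR},\tau}(r')$. An isomorphism $\psi:r'\to r''\nu$, unique up to a scalar, identifies target and source. We require $\sum_\tau\tr(\psi X_\tau)\ne0$ for all such subquotients.\medskip

General filtrations form a dense Zariski open set, since a unipotent change of coordinates translates $X_\tau$ arbitrarily. If the semisimplification of $\widetilde r$ satisfies (\ref{NH}), then a general filtration is admissible by (G1). The associated representation is potentially diagonalizable by Proposition \ref{pd}.

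\section{Patched representations}\label{patch}

Let $N$ be prime to $2p$ and put $G=\GL_N(F)$. Let $K_m$, for $m\ge2$, be the principal congruence subgroup of level $p^m$. Let $\rho:G_F\to\GL_N(\oo)$ be potentially crystalline with distinct Hodge--Tate weights. Let $R^\Box$ be the ring of lifts of $\overline\rho$ with determinant $\det\rho$. We only consider weights compatible with this determinant.

Let $R(h,m)$ be the reduced flat quotient of $R^\Box$ parametrizing de Rham lifts of weight $h$ whose inertial type belongs to a representation with $K_m$-fixed vectors. It is equidimensional, and the components of the potentially crystalline quotients are among its components \cite{Ki}.

For $g$ in the Weil group, the function $\tr\,\WD(g)$ lies in $R(h,m)[1/p]$. There is also an element $z_g$ of the Bernstein centre which acts on every constituent of $\pi(r)$ by $\tr\,r(g)$; see \cite[Lemma 3.2]{Sch}.\medskip

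{\bf Definition:} A {\it patched representation} for $\rho$ is a unitary Banach space representation $\Pi$ of $G$ with a central character, together with the following data. There is a commuting action of a complete noetherian local ring $R_\infty=R^\Box\widehat\otimes R'$. There is a power series ring $S_\infty$ over $\oo$, with augmentation ideal $\mathfrak a$, and a local homomorphism $S_\infty\to R_\infty$. We require:

(P1) The dual $M_\infty$ of the unit ball of $\Pi$ is finite projective over $S_\infty[[K_m\cap\SL_N(F)]]$. In particular the dual $\cM(h,m)$ of $\Hom_{K_m}(W(h),\Pi)$ is finite projective over $S_\infty[1/p]$.

(P2) The ring $R_\infty$ acts on $\cM(h,m)$ through $R(h,m)\widehat\otimes R'$, which is reduced and equidimensional of the same dimension as $S_\infty$. The element $z_g$ acts as $\tr\,\WD(g)$.

(P3) All constituents of the Hecke module $\cM(h,m)/\mathfrak a$ belong to generic representations.

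(P4) Let $h$ be the weight of $\rho$ and let $m$ be large. Let $C$ be the component of the potentially crystalline lifting ring through $\rho$. Then the support of $\cM(h,m)$ contains $C\times C'$ for some component $C'$ of $\Spec R'[1/p]$.

\begin{satz}\label{exist} Let $r$ and $h$, of dimension $n$, satisfy (\ref{NH}). There is an $N>n$ prime to $2p$, and a potentially crystalline $\rho$ of dimension $N$, with the following properties.

(a) $\WD(\rho)$ is cyclic and the Hodge filtration is general.

(b) Up to a unitary unramified twist, $\WD(\rho)$ has semisimplification $r\oplus r'$, and $\rho$ has weight $(h,h')$. The entries of $h'$ exceed those of $h$. The slopes of the constituents of $r'$ exceed those of the constituents of $r$.

(c) There is a patched representation for $\rho$.
\end{satz}

\pf Step 1: {\it A solvable group.} Choose a finite solvable group $\Sigma$ without quotients of order $p$ which contains an element $\sigma$ of order $n!$. For example, take a prime $\ell'\nmid p\,n!$, and let $\Sigma$ be the semidirect product of ${\mathbb Z}/\ell'$ with the subgroup of $({\mathbb Z}/n!)^{\ell'}$ of elements of sum zero.

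Let $\Omega$ be the additive group ${\mathbb F}_\ell[\Sigma]$, for a large prime $\ell\nmid2p$. Then $\sigma$ has at least $n$ cycles of each length $\le n$ on $\Omega$. Put $N=|\Omega|$. For $c>N$ prime to $p$, consider the monomial subgroups
$$H_0=\mu_c^\Omega\rtimes\Omega\ \subset\ H=\mu_c^\Omega\rtimes(\Omega\rtimes\Sigma)\ \subset\ \GL_N(k).$$
Both are absolutely irreducible and have no quotient of order $p$. For $H'\in\{H_0,H\}$ we have
\begin{equation}\label{coh}H^0(H',\mathfrak{sl}_N)=H^1(H',\mathfrak{sl}_N)=0.\end{equation}
Indeed, the order of $H_0$ is prime to $p$, and $H^1(H,\mathfrak{gl}_N)=H^1(\Omega\rtimes\Sigma,k^\Omega)=\Hom(\Sigma,k)=0$.

Moreover, every non-zero $H'$-submodule of $\mathfrak{sl}_N$ contains a non-zero vector fixed by an element of $H'$ with $N$ distinct eigenvalues. If the submodule meets the diagonal, use a diagonal element. Otherwise it contains a root line. It then contains all matrices with the support of the permutation matrix of some $0\ne\omega\in\Omega$. Among these is an element of $H_0$ with distinct eigenvalues, and this element fixes itself.

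Step 2: {\it The local representation.} Choose a cyclic $\widetilde r$ with semisimplification $r$, and a general filtration. This gives a representation $\rho_0$. Its semisimplified reduction is a sum of representations induced from characters of unramified extensions of degree $\le n$.

Assign these summands to cycles of $\sigma$, and assign the trivial character to the remaining cycles. For suitable $c$ we obtain $\overline\rho:G_F\to H$ with $\overline\rho\cong\overline\rho_0^{\rm ss}\oplus\overline\rho'$. Lift $\overline\rho'$ to a sum $\rho'$ of representations induced from crystalline characters. Take their weights distinct and large, and their slopes distinct and large. Then $\WD(\rho_0\oplus\rho')$ is cyclic.

Apply Lemma \ref{pert} to a small polydisc in the flag variety. It allows us to make the filtration of $\rho_0\oplus\rho'$ general without changing the reduction. This gives $\rho$ with (a) and (b).

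Step 3: {\it Globalization.} Let ${\mathcal G}=\GL_N\rtimes\{1,\jmath\}$, where $\jmath$ acts by $g\mapsto{}^tg^{-1}$. As in \cite[Appendix A]{EG} we apply \cite[Proposition 3.2]{Cal}. It gives a totally real field $L^+\ne{\mathbb Q}$ and a surjection $\overline r:G_{L^+}\to H\rtimes\{1,\jmath\}$ with the following properties. Complex conjugations map to conjugates of $\jmath$. All completions of $L^+$ above $p$ are $F$, and the local restrictions there are $\overline\rho$. The field cut out by $\overline r$ is linearly disjoint from ${\mathbb Q}(\zeta_p)$.

The fixed field $L$ of $H$ is a CM field in which the places above $p$ split. As $H$ has no quotient of order $p$, we have $\overline r(G_{L(\zeta_{p^\infty})})=H$. We repeatedly use solvable totally real base changes with prescribed local behaviour, linearly disjoint from a given field \cite[Lemma 4.1.2]{CHT}. A first one, split at $p$, makes $\overline r$ unramified at the finite places outside $p$.

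Let $L'/L'^+$ be any CM extension split above $p$. Homomorphisms from $G_{L'^+}$ to $\oo^\times\rtimes\{1,\jmath\}$ of the above kind correspond to characters of the profinite group $U(1)(L'^+)\backslash U(1)({\mathbb A}^\infty)$. The local units at $p$ inject into this group. Hence a residual character has a finitely ramified lift with any prescribed compatible restriction to inertia at $p$.

In this way we choose a lift $\psi$ of $\det\overline r$ which agrees with $\det\rho$ on inertia at $p$. A further base change makes it unramified outside $p$. At each place above $p$ we twist $\rho$ by an unramified character with trivial reduction, so that its determinant becomes $\psi$.

Step 4: {\it Patching.} Let ${\mathbb G}$ be the unitary group in $N$ variables for $L/L^+$ which is compact at infinity and quasi-split at all finite places. We take automorphic forms with the central character given by $\psi$ and with hyperspecial level outside $p$, localized at $\overline r$. We take deformations with determinant $\psi$, unramified outside the set $S$ of places above $p$ and $\infty$. They are framed at $S$ by $\SL_N$. Let $R^{\rm loc}$ be the completed tensor product of the local lifting rings at $S$.

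Since $p=2$ is allowed, we verify the inputs of the Taylor--Wiles--Kisin method. They hold with either $H$ or $H_0$ as the image of $G_{L(\zeta_{p^\infty})}$.

($\alpha$) {\it Local dimensions.} The lifts at a real place are the symmetric matrices of given determinant. They form a smooth scheme of relative dimension $N(N+1)/2-1$. So when we impose the rings $R(h,m)$ above $p$, the dimension of $R^{\rm loc}$ becomes $1+|S|(N^2-1)$.

($\beta$) {\it Presentation.} The framed global ring has the form
$$R^{\rm loc}[[x_1,\dots,x_b]]/(f_1,\dots,f_b).$$
This is the computation of \cite[\S4.1]{Ki2}. Since $H^0(\mathfrak{sl}_N(1))=0$, global $H^2$ surjects onto the sum of the local $H^2$. So the number of generators minus the bound for the number of relations is the sum over $S$ of the local values of $h^0-h^1+h^2$, minus the global value. This is zero by Tate's formulae.

($\gamma$) {\it Taylor--Wiles primes.} By (\ref{coh}) and inflation--restriction, a non-zero class in $H^1(G_{L^+,S},\mathfrak{sl}_N(1))$ stays non-zero over the field cut out by $\overline r$ and $\zeta_{p^j}$. By the end of step 1 and Chebotarev's theorem, it is non-zero at some place which splits in $L$, has norm $\equiv1$ modulo $p^j$, and has Frobenius with distinct eigenvalues. So for a fixed $g$ and every $j$ there are $g$ such places which kill the dual Selmer group. The corresponding framed global ring is generated over $R^{\rm loc}$ by $g(N-1)$ elements. The group of diamond operators has rank $g(N-1)$.

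($\delta$) {\it Freeness.} Suppose that $\gamma\in{\mathbb G}(L^+)$ lies in the product of the centre and a compact open subgroup whose component at some place above $p$ is $K_m$. Then $\gamma^N/\det\gamma$ has finite order and lies in the torsion free group $K_m$, so it is trivial. Thus stabilizers have order prime to $p$ modulo the centre. Therefore the spaces of forms are projective over the relevant group rings.

($\varepsilon$) {\it Galois representations.} They exist and satisfy local-global compatibility and purity at all places \cite{La,Ca}. By Carayol's lemma we get a representation of $G_L$ over the Hecke algebra. Its conjugate self-duality pairing is symmetric, because $N$ is odd. Its extension to a ${\mathcal G}$-valued lift with determinant $\psi$ exists and is unique, because $p\nmid N$.

With these inputs the patching construction of \cite[\S2]{CEG} applies. At the Taylor--Wiles primes we use Iwahori level as in \cite[\S5]{KT}. We take infinite level at one place above $p$, and keep the weight and the level fixed at the others. Finally we twist by $\epsilon^{(N-1)/2}\circ\det$.

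This gives $\Pi$ with (P1). The equality of dimensions in (P2) follows from ($\alpha$) and ($\gamma$). The assertion about $z_g$ holds at every finite level and passes to the limit, as in \cite[Lemma 4.17]{CEG}. Property (P3) holds because $\overline r|_{G_L}$ is irreducible, so that the base changes to $\GL_N$ of the automorphic representations concerned are cuspidal.

By (P1) and (P2), the support of $\cM(h,m)$ is a union of irreducible components. An automorphic point is pure, and hence is a smooth point of the local rings \cite{Al}. So it lies on only one component, and this component is in the support. It follows in the usual way that the global deformation ring with these local components is finite over $\oo$, and that all its points in characteristic zero are automorphic.

Step 5: {\it Proof of (P4).} We use the method of Khare and Wintenberger \cite{KW}. Let $R$ be the global deformation ring with the component through $\rho$ imposed at each place above $p$. By ($\alpha$) and ($\beta$) we have $\dim R\ge1$.

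Recall that $\rho$ is potentially diagonalizable. Choose a solvable CM extension $L_1/L$ with the following properties. The images of $G_{L_1}$ and of $G_{L_1(\zeta_{p^\infty})}$ are $H_0$. At each place above $p$, the restriction of $\rho$ has trivial reduction and lies on the crystalline component of a sum of characters $\chi_1\oplus\dots\oplus\chi_N$.

Then $\overline r|_{G_{L_1}}$ is induced from a character $\overline\chi$ of an abelian CM extension of $L_1$ with group $\Omega$. The places above $p$ split completely in this extension. As in step 3, lift $\overline\chi$ to a conjugate self-dual character $\chi$ which agrees with the $\chi_j$ on the $N$ inertia groups above each chosen place. The quotient of $\psi$ by $\det{\rm Ind}\,\chi$ has finite $p$-power order. Twisting $\chi$ by its $N$-th root, we make it trivial.

After a further solvable base change, ${\rm Ind}\,\chi$ is unramified outside $p$. At $p$ it is then a sum of unramified twists of the $\chi_j$, so it lies on the same component as $\rho$. It is automorphic for ${\mathbb G}$ by automorphic induction and descent \cite{AC,La}.

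By step 4, applied over $L_1$, the deformation ring $R_1$ with these components is finite over $\oo$ and its points are automorphic. The restriction map $R_1\to R$ is finite. Indeed, $R$ is generated by traces, and modulo the maximal ideal of $R_1$ the universal representation has finite image. So $R$ is finite over $\oo$, and therefore has a point in characteristic zero. This point is automorphic over $L_1$, hence over $L$ by solvable descent. Step 4 now gives (P4).\eb

\section{Locally algebraic vectors I}\label{lav1}

In this section and the next, $\rho$ is $N$-dimensional and satisfies (a) and (c) of Theorem \ref{exist}. We now write $h$ for its weight and $r$ for the semisimplification of $\WD(\rho)$. Fix an $E$-point $\pp$ of $C\times C'$ above $\rho$, and fix a large $m$. Put
$$\Pi^{\rm sm}=\varinjlim_j\Hom_{K_j}(W(h),\Pi).$$
Let $\widehat S$ be the completion of $S_\infty[1/p]$ at the image of $\pp$.

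Let $\br=(r_1,\dots,r_d)$ be an ordering of the constituents of $r$. Put $n_j=\dim r_j$ and $a_j=n_1+\dots+n_j$. Let $P=MU$ be the corresponding upper triangular parabolic subgroup. Let $J$ be Emerton's Jacquet functor for $P$ \cite{Em1}. We twist it so that positive elements of $M$ act by the unnormalized Hecke operators, which do not increase norms.

For a family of integers $h'$ which is increasing within each block $h'^{(j)}$, put
$$\sigma(\br,h')=\bigotimes_{j=1}^d\ \pi(r_j)\otimes W(h'^{(j)})\otimes(\epsilon^{a_{j-1}}\circ\det).$$
The constituents of $J(\pi(r)\otimes W(h))$ are of the form $\sigma(\br,h)$. The element ${\rm diag}(\varpi\cdot1_{a_j},1_{N-a_j})$ acts on $\sigma(\br,h')$ by a scalar of valuation
\begin{equation}\label{slope}\sum_{i\le j}t_N(r_i)-\sum_\tau\sum_{i\le a_j}h'_{\tau,i}.\end{equation}

Let ${\mathbb T}$ be the Bernstein variety of unramified twists of $\br$. Near $\br$ its points are written $(r_j\otimes\ur(\alpha_j))_j$. Let ${\mathcal W}$ be a small polydisc around $0$ in the hyperplane $\sum_jn_jw_j=0$. For $w\in{\mathcal W}$ let $\epsilon^w$ be the character $\prod_j\exp(w_j\log\epsilon)\circ\det$ of $M$.

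We use the patched Bernstein eigenvariety of Breuil and Ding \cite[\S\S3.1, 3.3]{BD}, which builds on \cite{Em1} and \cite{BHS}. It is the support $\cE(h')$ of a coherent sheaf $\cF$ on $({\rm Spf}\,R_\infty)^{\rm rig}\times{\mathbb T}\times{\mathcal W}$. Let $\Pi^{\rm an}$ denote the $R_\infty$-analytic vectors. We need the following properties.

(E1) The restriction of $\cF$ to $w$ is dual to the multiplicity space in $J(\Pi^{\rm an})$ of the locally algebraic cuspidal type of $\sigma(\br,h')$, twisted by $\epsilon^w$. In particular, $({\mathfrak q},\br',w)\in\cE(h')$ if and only if $\sigma(\br',h')\otimes\epsilon^w$ embeds into $J(\Pi^{\rm an}[{\mathfrak q}])$.

(E2) Every point has a basis of affinoid neighbourhoods $\cU$, each finite over a polydisc ${\mathcal B}\subset({\rm Spf}\,S_\infty)^{\rm rig}\times{\mathcal W}$, such that $\cF(\cU)$ is finite projective over $\cO({\mathcal B})$.

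Their construction uses only (P1). The fixed central character is harmless because $p\nmid N$: one twists $M_\infty$ by the universal deformation of the trivial character of $F^\times$, and restricts afterwards.

Suppose that $h'$ is increasing throughout. Let $h'^{j,\tau}$ be obtained by exchanging $h'_{\tau,a_j}$ and $h'_{\tau,a_j+1}$. The kernel of the map from the generalized Verma module onto $W(h')$ is generated by the generalized Verma modules for the $h'^{j,\tau}$. This gives the following criterion.

(E3) If $({\mathfrak q},\br',0)$ lies on none of the $\cE(h'^{j,\tau})$, then at this point $\cF|_{w=0}$ coincides with the sheaf defined by the locally $W(h')$-algebraic vectors.

Let $\cU$ be a neighbourhood as in (E2) of a point with $w=0$. Call $w$ {\it far} if $w\in2(p-1){\mathbb Z}^d$ and all differences $w_j-w_{j+1}$ are large in terms of $\cU$. Points with far $w$ are Zariski dense in $\cU$. For far $w$ we have
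$$\sigma(\br',h')\otimes\epsilon^w=\sigma((r'_j\nu^{w_j})_j,\,h'-w).$$

\begin{lem}\label{far} (a) At a point of $\cU$ with far $w$, the Galois representation is potentially crystalline. Its $(\varphi,\Gamma)$-module has a flag such that $\gr_j\otimes\epsilon^{-w_j}$ is de Rham, with Weil representation $r_j\otimes\ur(\alpha_j)$ and weights $h'^{(j)}$.

(b) $\cU$ is reduced.
\end{lem}

\pf (a) The quantities (\ref{slope}) are bounded on $\cU$, and they are non-negative on any eigenvariety. Passing from $h'-w$ to $(h'-w)^{j,\tau}$ lowers the $j$-th one by roughly $w_j-w_{j+1}$. So (E3) applies, and $\cF|_w$ comes from $\cM(h'-w,m')$ for some $m'$.

By (P2) the Galois representation is de Rham of weight $h'-w$, and the constituents of its Weil representation are the $r_j\ur(\alpha_j)\nu^{w_j}$. Their slopes are far apart, so the monodromy vanishes. Weak admissibility and the boundedness of (\ref{slope}) force the filtration to be transversal to the slope flag. Now apply Berger's correspondence \cite{Be}.

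(b) At such a point the constituents have distinct slopes. By linear independence of characters, the $z_g$ therefore generate the completed local ring of ${\mathbb T}$. By (P2), $\cO(\cU)$ thus acts on the completed stalk of $\cF|_w$ through a completion of $(R(h'-w,m')\widehat\otimes R')[1/p]$. This ring is reduced and the module is maximal Cohen--Macaulay, so its annihilator is a radical ideal. Hence a nilpotent element of $\cO(\cU)$ kills $\cF|_w$ for all far $w$. By (E2) it is zero.\eb

\begin{lem}\label{sec} Let $D$ be a $(\varphi,\Gamma)$-module over $\cU$ and let $y\in\cU$ have $w=0$. Suppose that $\dim H^0(D_y)=1$, and that $H^0(D_x)\ne0$ for all $x$ with far $w$. After shrinking $\cU$ there is an $s\in H^0(D)$ with $s_y\ne0$.
\end{lem}

\pf By \cite[Theorem 4.4.5]{KPX} the cohomology of $D$ is computed by a perfect complex in degrees $0,1,2$, compatibly with base change. Near $y$ we can take its term of degree $0$ free of rank one. The first differential then vanishes on a dense set of points. As $\cU$ is reduced, it vanishes.\eb

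The next proposition adapts the interpolation of filtrations in \cite{KPX} and \cite{BD}. No genericity of $r$ is needed.

\begin{pro}\label{fil} Put $y=(\pp,\br,0)$.

(a) The point $y$ lies on none of the $\cE(h^{j,\tau})$.

(b) Suppose that $y\in\cE(h)$. Near $y$, the universal $(\varphi,\Gamma)$-module $D$ has a flag of direct summands $D_j$. It specializes to the flag of Lemma \ref{far} at points with far $w$, and to the flag given by $\br$ at $y$.
\end{pro}

\pf Suppose that $y\in\cE(h')$, where $h'$ is $h$ or some $h^{j,\tau}$. We construct the $D_j$ by induction, shrinking $\cU$ as needed. Fix an integer $b$ below all entries of $h$. Let $\Delta_j$ be the de Rham $(\varphi,\Gamma)$-module with Weil representation $r_j$ and all weights equal to $b$. Consider
$$\Hom(\Delta_j\otimes\ur(\alpha_j)\epsilon^{w_j},\ D/D_{j-1}).$$
At $y$ and at points with far $w$, every map of Weil representations respects the filtrations, by the choice of $b$. So $H^0$ is non-zero at points with far $w$. At $y$ it is one-dimensional, because $\WD(\rho)$ is cyclic. Lemma \ref{sec} gives a morphism $s$ with $s_y\ne0$, and $s_y$ is injective as $r_j$ is irreducible.

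Let $t=\prod_\tau t_\tau$, up to a unit, be the usual factorization in the Robba ring. Put $e_\tau=\sum_ih'^{(j)}_{\tau,i}-n_jb$. At points with far $w$, the map $\wedge^{n_j}s$ is divisible by $\prod_\tau t_\tau^{e_\tau}$. By density and reducedness it is divisible by this element over $\cU$. On the other hand, by (G1), the exact power of $t_\tau$ dividing $\wedge^{n_j}s_y$ is $\sum_ih^{(j)}_{\tau,i}-n_jb$. Hence
\begin{equation}\label{ineq}\textstyle\sum_ih'^{(j)}_{\tau,i}\le\sum_ih^{(j)}_{\tau,i}.\end{equation}

Suppose that $h'^{(j)}=h^{(j)}$. Then the quotient of $\wedge^{n_j}s$ by $\prod_\tau t_\tau^{e_\tau}$ is saturated at $y$. It stays saturated near $y$, since by Frobenius this can be tested on one compact annulus. It satisfies the Pl\"ucker relations, so it defines a direct summand $D_j/D_{j-1}$ with the required specializations.

For $h'=h$ this proves (b). For $h'=h^{j,\tau}$ the induction runs up to the $j$-th block, where (\ref{ineq}) fails. This proves (a).\eb

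Suppose now that $r_{i+1}\cong r_i\nu^{-1}$ for some $i$. Put
$$f=\alpha_i/\alpha_{i+1}-1,\qquad {\mathsf w}=w_i-w_{i+1}.$$

\begin{pro}\label{gs} If $y\in\cE(h)$, then $f$ divides ${\mathsf w}$ in the completed local ring of $\cE(h)$ at $y$.
\end{pro}

\pf Put $\delta=\epsilon^{1+{\mathsf w}}\ur(1+f)$, and consider $\Hom(\gr_iD,\gr_{i+1}D\otimes\delta)$. Take $y$, or a point with far $w$, and twist by $\epsilon^{-w_i}$. Then source and target are de Rham with the same irreducible Weil representation. The weights of the source are $h^{(i)}$. Those of the target are $h^{(i+1)}-1$, and none of these is smaller than a weight of the source. So $H^0$ is one-dimensional at all these points. Lemma \ref{sec} gives a morphism
$$\psi:\gr_iD\longrightarrow\gr_{i+1}D\otimes\delta\qquad\mbox{with }\psi_y\ne0.$$

Let $\xi\in H^1(\Hom(\gr_{i+1}D,\gr_iD))$ be the class of $D_{i+1}/D_{i-1}$. Put $c=\tr(\psi\xi)$. This is a class in $H^1$ of the rank one module attached to $\delta$.

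Its specialization $c_y\in H^1(G_F,E(1))$ is the crystalline extension with Hodge parameter $(\tr(\psi_yX_\tau))_\tau\in F\otimes E$, in the notation of (G2). So $c_y$ is the Kummer class of the element of $\cO_F^\times\widehat\otimes E$ with this logarithm, up to sign. By local class field theory and (G2),
\begin{equation}\label{cup}\log\epsilon\cup c_y=\pm\textstyle\sum_\tau\tr(\psi_yX_\tau)\ne0.\end{equation}

Suppose that $f$ does not divide ${\mathsf w}$. Then the completed local ring has an artinian quotient $B$ in which $f=0$, ${\mathsf w}\ne0$ and ${\mathsf w}\,{\mathfrak m}_B=0$. Over $B$ we have $\delta=\epsilon\cdot(1+{\mathsf w}\log\epsilon)$. The span of $1$ and ${\mathsf w}$ is a direct summand of the $G_F$-module $B(\delta)$. It is the extension of $E(1)$ by itself with class $\log\epsilon$. The class $c$ gives a lift of $c_y$ to this extension. Hence $\log\epsilon\cup c_y=0$, contradicting (\ref{cup}).\eb

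Let $\cM_\br$ be the completed stalk at $(\pp,\br)$ of the dual of the cuspidal multiplicity space in the Jacquet module of $\Pi^{\rm sm}$. By (P1) it is finite free over $\widehat S$.

\begin{kor}\label{free} If $r_{i+1}\cong r_i\nu^{-1}$, then $\cM_\br/f\cM_\br$ is free over $\widehat S$.
\end{kor}

\pf By Proposition \ref{fil}(a) and (E3) we have $\cM_\br=\widehat\cF_y/(w_1,\dots,w_d)$. We may assume that this is non-zero. Complete ${\mathsf w}$ to a system of linear coordinates on ${\mathcal W}$, and let $\cF'$ be the quotient of $\widehat\cF_y$ by the other coordinates. By (E2) it is finite free over $\widehat S[[{\mathsf w}]]$.

Since $f$ divides ${\mathsf w}$, it is a non-zero-divisor on $\cF'$, and $\cF'/f\cF'=\cM_\br/f\cM_\br$. This module is therefore Cohen--Macaulay of dimension $\dim\widehat S$. It is finite over the regular ring $\widehat S$, so it is free.\eb

\section{Locally algebraic vectors II}\label{lav2}

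For an ordering $\br$, let $I(\br)$ be the normalized parabolic induction of the cuspidal representations attached to $r_1,\dots,r_d$, twisted by $\nu^{(N-1)/2}\circ\det$. Thus $I(\br)=\pi(r)$ if the slopes of the $r_j$ are non-decreasing. We use the following standard facts.

The representation $I(\br)$ has exactly one generic constituent, and it occurs once. Each $\pi(r,\mon)$ has a unique irreducible subrepresentation, and it is generic \cite{JS}. The representation induced from $(r_i,r_{i+1})$ is irreducible unless $r_{i+1}\cong r_i\nu^{\pm1}$ \cite{Ze}. If $r_{i+1}\cong r_i\nu^{-1}$, it has two constituents. One is a generalized Steinberg representation, with exponent $(r_i,r_{i+1})$. The other is non-generic, with exponent $(r_{i+1},r_i)$.

\begin{satz}\label{ihara} Every irreducible subrepresentation of $\Pi^{\rm sm}[\pp]$ is generic.
\end{satz}

\pf Let $\widehat\cM$ be the completion of $\cM(h,m)$ at $\pp$. Let $\cV$ be the smooth representation over $\widehat S$ corresponding to the Hecke module $\Hom_{\widehat S}(\widehat\cM,\widehat S)$. By (P2) all constituents of $\Pi^{\rm sm}[\pp]$ have the cuspidal support of $\pi(r)$. So the special fibre $\overline\cV$ contains $\Pi^{\rm sm}[\pp]$. The part of the Jacquet module of $\cV$ belonging to an ordering $\br$ is $\cV_\br=\Hom_{\widehat S}(\cM_\br,\widehat S)$.

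Step 1: {\it All geometric constituents of the generic fibre of $\cV$ are generic.}

It suffices to prove this for the projective $S_\infty[1/p]$-module $\cM(h,m)$. Suppose that its generic fibre has a non-generic constituent over some finite extension of the fraction field. Reduce it along a discrete valuation centred at $\mathfrak a$. The twisted Jacquet functor is exact and commutes with base change, so the reduction has no generic constituent. This contradicts (P3) by the Brauer--Nesbitt principle.

Step 2: Let $r_{i+1}\cong r_i\nu^{-1}$, and let $\br'$ be obtained from $\br$ by exchanging these two entries. Let $P'\supset P$ be obtained by merging the two blocks. By \cite{BK}, the relevant block of its Levi subgroup is governed by an affine Hecke algebra of type $A_1$, tensored with Laurent polynomials. Its two intertwining elements give $\widehat S$-linear maps
$$a:\cV_{\br'}\longrightarrow\cV_\br,\qquad b:\cV_\br\longrightarrow\cV_{\br'},$$
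and both $ab$ and $ba$ equal $f$ up to a unit.

{\it Claim: The map $a$ is injective on the special fibre.}

First consider the generic fibre. A non-zero kernel of $a$ would give a non-generic irreducible subrepresentation of the Jacquet module for $P'$. A non-zero cokernel of $b$ would give a non-generic irreducible quotient of it. By the two adjointness theorems, the generic fibre of $\cV$ would then have a constituent in common with the parabolic induction of a non-generic representation. This is excluded by step 1.

So generically $a$ is injective and $b$ is surjective. Hence the generic rank of $f$ on $\cV_\br$ is the rank of $\cV_{\br'}$. By Corollary \ref{free}, $f$ has the same rank on the special fibre. As $f$ factors through $a$, the claim follows.

Step 3: Let $\pi'\subset\overline\cV$ be irreducible. Let $\br'$ be an exponent of $\pi'$ with two adjacent entries of strictly decreasing slope. We claim that exchanging them gives another exponent of $\pi'$. If the two entries induce irreducibly, this is clear. Otherwise we are in the situation of step 2, and $a$ is injective on the Jacquet module of $\pi'$.

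Repeating this, we find an exponent $\br$ with non-decreasing slopes. By Frobenius reciprocity $\pi'$ embeds into $I(\br)=\pi(r)$. So $\pi'$ is generic.\eb

\begin{satz}\label{emb} The representation $\pi(r)\otimes W(h)$ embeds into $\Pi[\pp]$.
\end{satz}

\pf We use a one-parameter deformation, in the spirit of \cite{EH}. Order the constituents $r_j$ by non-decreasing slope. Choose distinct integers $c_j$ with $\sum_jn_jc_j=0$. Deform $\WD(\rho)$ over $E[[z]]$ by changing the diagonal entries of the Jordan blocks, so that the constituents become $r_j\otimes\ur(\exp(c_jz))$. Keep the filtration constant.

Modulo each power of $z$ we obtain a successive extension of admissible filtered modules. So we get a potentially crystalline deformation of $\rho$ with constant determinant. By \cite{Ki} it defines a map $\Spec E[[z]]\to C$. Keeping the point of $C'$ fixed, we obtain $R_\infty\to E[[z]]$. By (P4) the Hecke module
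$$\cL=\Hom_{R_\infty}(\cM(h,m),E[[z]])$$
is non-zero. It is finite free over $E[[z]]$, and $\cL/z\cL$ embeds into $\Pi^{\rm sm}[\pp]^{K_m}$.

Let $I$ be the representation over $E[[z]]$ induced from the deformed constituents. Then $I/zI=\pi(r)$, and $I[1/z]$ is absolutely irreducible because the $c_j$ are distinct. By (P2) all constituents of $\cL[1/z]$ have the cuspidal support of $I[1/z]$. So there is a non-zero map $I^{K_m}\to\cL[1/z]$. After scaling by a power of $z$, it lands in $\cL$ and is non-zero modulo $z$. This gives a non-zero $G$-map $\pi(r)\to\Pi^{\rm sm}[\pp]$.

By Theorem \ref{ihara} its image has a generic constituent. The only generic constituent of $\pi(r)$ is its socle. Hence the map is injective.\eb

\section{Invariant norms}\label{norms}

We return to the notation of the introduction, and define $I(\br)$ as above with $n$ in place of $N$.

\begin{lem}\label{sort} For each ordering $\br$ there is a map $I(\br)\to\pi(r)$ whose kernel has no generic constituent. For each $\mon$ there is an embedding $\pi(r,\mon)\hookrightarrow\pi(r)$.
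\end{lem}

\pf Exchange adjacent entries of decreasing slope, one pair at a time. The corresponding intertwining operator is either an isomorphism, or its image is induced from the generalized Steinberg representation. In both cases it preserves the generic constituent. The composite is the required map.

The representation $\pi(r,\mon)$ embeds into some $I(\br)$. Its socle is generic, so the composite map to $\pi(r)$ is injective.\eb

{\sc Proof} of Theorem \ref{main}: Assume (iii). By Lemma \ref{sort} it suffices to prove (iv) for $\mon=0$. Take $N$, $\rho$, $r'$, $h'$ and $\Pi$ from Theorem \ref{exist}. The unitary unramified twist in that theorem does not affect (iv), so we ignore it. By Theorem \ref{emb},
$$V=\pi(r\oplus r')\otimes W(h,h')$$
embeds into $\Pi[\pp]$. This Banach space representation is unitary, and it is admissible by (P1).

Let $P=MU$ have Levi subgroup $\GL_n(F)\times\GL_{N-n}(F)$. The slopes of $r'$ exceed those of $r$. So $\pi(r\oplus r')$ is induced from twists of $\pi(r)$ and $\pi(r')$, and these two have disjoint cuspidal supports. By the geometric lemma, $J(V)$ has the direct summand
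$$V_0=\big(\pi(r)\otimes W(h)\big)\boxtimes\big(\pi(r')\otimes W(h')\otimes(\epsilon^n\circ\det)\big).$$
By (\ref{slope}) and the equality in (\ref{NH}), the centre of $M$ acts on $V_0$ by a unitary character.

Let $U_0\subset U$ be a compact open subgroup. The canonical lift embeds $V_0$ into $\Pi[\pp]^{U_0}$, equivariantly for the Hecke action. Hence $V_0$ embeds into the ordinary part ${\rm Ord}_P(\Pi[\pp])$. This is an admissible unitary Banach space representation of $M$ \cite[\S3.4]{Em2}.

Choose a compact open subgroup $K'$ of $\GL_{N-n}(F)$ which fixes a non-zero vector of $\pi(r')$. Then
$$\Hom_{K'}\big(W(h')\otimes(\epsilon^n\circ\det),\ {\rm Ord}_P(\Pi[\pp])\big)$$
is an admissible unitary representation of $\GL_n(F)$. It contains $\pi(r)\otimes W(h)$.\eb

{\sc Proof} of Corollary \ref{ps}: We have $V=I(\br)$, and $h_{\tau,i}=i-1$. Pull back an invariant norm on $\pi(r)$ along the map of Lemma \ref{sort}. The kernel of the resulting seminorm has no generic constituent. So it is zero if the socle of $V$ is generic.\eb

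{\bf Remark:} We make no assertion about norms on reducible principal series whose socle is not generic. They are not among the representations of \cite{BS}.

\end{document}
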